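\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\Span}[1]{\langle#1\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}

\begin{document}
\title[The optimal growth exponent]
{The optimal growth exponent in finite simple groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

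\begin{abstract}
  Let $A$ generate a finite simple group $L$ of Lie type of rank $r$.
  We show that either $A^3=L$ or $|A^3|\ge r^{-r}|A|^{1+c/r^2}$, where
  $c>0$ is an absolute constant. We also construct examples showing
  that the exponent is best possible apart from the value of $c$.
  Hence the exponent $\e(r)$ in the product theorem of Pyber--Szab\'o
  and Breuillard--Green--Tao has order $1/r^2$, rather than the
  predicted $1/r$. It follows that every connected Cayley graph of $L$
  has diameter at most $r^{O(r^3)}(\log|L|)^{O(r^2)}$.
\end{abstract}

\maketitle

\section{Introduction}

For a generating set $A$ of a finite group $G$ let $\diam(G,A)$ be the
least $d$ such that each element of $G$ is a product of at most $d$
elements of $A$. When $A$ is symmetric this is the diameter of the
Cayley graph. Much of the work on growth in finite groups is motivated
by the following problem \cite{BS}.

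\begin{conj}[Babai]
  The bound $\diam(L,A)\le(\log|L|)^{O(1)}$ holds uniformly over all
  non-abelian finite simple groups $L$ and all their generating sets $A$.
\end{conj}

Helfgott \cite{He1}, \cite{He2} settled the cases $PSL(2,p)$ and
$PSL(3,p)$ by showing that generating sets expand under
multiplication. Pyber and Szab\'o \cite{PS} and, independently,
Breuillard, Green and Tao \cite{BGT} extended this to groups of any
fixed rank.

\begin{thm}[Product theorem] \label{product}
  If $A$ generates a finite simple group $L$ of Lie type of rank $r$
  and $A^3\ne L$, then $|A^3|\gg_r|A|^{1+\e}$ for some $\e>0$
  depending only on $r$.
\end{thm}

Let $\e(r)$ be the supremum of the exponents for which this statement
is true. Pyber and Szab\'o gave examples showing that $\e(r)=O(1/r)$,
and in the introduction of \cite{PS} they predicted that $1/r$ is the
correct order. We show that the correct order is $1/r^2$.
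The lower bound is our main result.

\begin{thm} \label{main}
  There is an absolute constant $c>0$ with the following property.
  If $A$ generates a finite simple group $L$ of Lie type of rank $r$,
  then either $A^3=L$ or
  $$
  |A^3|\ge r^{-r}\,|A|^{1+c/r^2} \;.
  $$
\end{thm}

There is no restriction on the field, and twisted groups are included.
The matching upper bound is the following.

\begin{thm} \label{example}
  For every $r\ge3$ and every prime $p$ there are arbitrarily large
  generating sets $A$ of groups $L=PSL(r+1,q)$, $q$ a power of $p$,
  such that $A^3\ne L$ and
  $$
  |A^3|\le(r+2)\,|A|^{1+\frac{2}{(r-1)(r-2)}} \;.
  $$
\end{thm}

It is shown in \cite{PS} that the implied constant in
Theorem~\ref{product} can be taken to be $1$ after decreasing $\e$.
For this version, and for diameters, we obtain the following.

\begin{cor} \label{corollary}
  Let $A$ generate a finite simple group $L$ of Lie type of rank $r$.
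  \begin{enumerate}[\indent(a)]
  \item Either $A^3=L$ or $|A^3|\ge|A|^{1+c'/(r^3\log 2r)}$, where
    $c'>0$ is absolute.
  \item $\diam(L,A)\le r^{O(r^3)}(\log|L|)^{O(r^2)}\le(\log|L|)^{O(r^3)}$.
  \end{enumerate}
\end{cor}

We have not been able to remove the factor $r^{-r}$ from
Theorem~\ref{main}. Thus the best exponent in part (a) is only located
between the orders $1/(r^3\log r)$ and $1/r^2$. The factor matters
only for sets of size $r^{O(r^3)}$; for larger sets it is absorbed by
halving $c$.

The argument of \cite{BGT} gives no explicit dependence on $r$, and
the constants of \cite{PS} are of tower type. The closest quantitative
work is that of Bajpai, Dona and Helfgott on untwisted classical groups.
In \cite{BDH2} they prove dimensional estimates involving products of
length exponential in $r^2$, and deduce a growth theorem and the
diameter bound
$\exp\big(\exp(O(r^2\log r))\big)(\log|L|)^{O(r^2\log r)}$.
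In \cite{BDH1} they obtain the bound $(\log|L|)^{O(r^4)}$ when the
characteristic is not too small compared to $r$.
Corollary~\ref{corollary}(b) improves both. Over small fields the bound
$q^{O(r\log^2r)}$ of Halasi, Mar\'oti, Pyber and Qiao \cite{HMPQ}
remains stronger. See \cite[Section~1.1]{JM} for the present state of
Babai's conjecture.

\subsection{Methods}

The known proofs of Theorem~\ref{product} begin by escaping from
subvarieties, which leads to estimates of Larsen--Pink type \cite{LP}.
If $|A^3|\le K|A|$ then a word of length $k$ costs a factor of about
$K^k$, and the words needed for escaping are very long. We use the
hypothesis of generation differently.

Consider $A\subseteq SL(n,q)$, assume that $K\ge n^n$, and let $Q$ be a
large fixed power of $K$. We look at those irreducible varieties $Z$
which cannot be distinguished from $A\cap Z$ by polynomials of degree
at most $Q$. The sets $Z^{-1}Z$ generate a connected algebraic group $R$.

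If $R$ is soluble then it fixes a line. A matrix is determined up to a
scalar by the images of $2n$ translates of this line, which are reached
by words of length at most $2n$. We show that a large part of $A$ sends
each of them to only $K^{O(n)}$ places. This gives $|A|\le K^{O(n^2)}$,
and it is the source of the exponent $1/r^2$.

If $R$ is not soluble, let $S$ be one of its simple quotients. The main
step (Theorem~\ref{spreading}) shows that the image of $A^2\cap R$ lies
on no hypersurface of $S$ of degree $Q/K^{O(1)}$. It is essential that
the exponent lost here does not depend on the rank. To achieve this we
combine an inequality for Hilbert functions with a new growth theorem
for closed subsets of $S$ (Theorem~\ref{closed-growth}).
Next we adapt the dichotomy for maximal tori from \cite{PS} and
\cite{BGT}, in a form which needs information on hypersurfaces only,
and find that a small power of $A$ covers a finite group of Lie type
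in $S$. Using a version of the affine conjugating trick of Eberhard,
Murphy, Pyber and Szab\'o \cite{EMPS} we lift it to a quasirandom
subgroup inside a small power of $A$. Then $A$ must be almost the
whole group.

Like the results on linear groups in \cite{PS}, the proof uses
Weisfeiler's theorem, hence the classification of finite simple
groups. For $L$ of bounded rank we simply quote \cite{PS}.

\section{Notation}

Throughout, $F$ is the algebraic closure of $\mathbb F_p$, and
topological terms refer to the Zariski topology. The rank of a finite
group of Lie type is that of the corresponding algebraic group.
We write $x^g=g^{-1}xg$ and $[x,g]=x^{-1}x^g$. For a finite group
$G\neq1$ we denote by $\Sol(G)$ its soluble radical and by $m(G)$ the
least degree of a non-trivial complex representation.

From now on all implied constants are absolute, and $K\ge2$. In a
hypothesis such as $Q\ge K^C$ the letter $C$ stands for a sufficiently
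large absolute constant, which may vary from one statement to another.

A \emph{$K$-approximate group} is a finite symmetric set $A\ni1$ such
that $A^2$ is covered by at most $K$ left translates of $A$. This
property passes to homomorphic images. Part (a) below is in
\cite[Section~3]{Ta}, and part (b) is immediate from the definition.

\begin{fact} \label{approx}
  \begin{enumerate}[(a)]
  \item If $|A^3|\le K|A|$ then $(A\cup A^{-1}\cup\{1\})^3$ is a
    $K^{O(1)}$-approximate group of size at most $K^{O(1)}|A|$.
  \item Let $A$ be a $K$-approximate group, $H$ a subgroup and $k\ge2$.
    Then $A^k$ is covered by $K^{k-1}$ left translates of $A$, and
    $A^k\cap H$ by $K^{k-1}$ left translates of $A^2\cap H$.
    In particular $A^k\cap H$ is a $K^{2k-1}$-approximate group.
  \end{enumerate}
\end{fact}

We use (b) without further reference. The next lemma collects standard
consequences of quasirandomness (\cite{Go}, \cite{BNP}, \cite{NP}).

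\begin{lem} \label{gowers}
  Let $X,Y$ be non-empty subsets of a finite group $G$.
  \begin{enumerate}[\indent(a)]
  \item If $|X|>|G|/m(G)^{1/3}$ then $X^3=G$.
  \item $|XY|\ge\frac12\min\big(|G|,\,m(G)|X||Y|/|G|\big)$.
  \item If $Y$ contains all commutators then
    $|XY|\ge\frac12\min\big(|G|,\,m(G)^4|X|\big)$.
  \item If $Y$ contains the conjugacy class of $g$, and
    $|\chi(g)|\le\lambda\chi(1)$ for all non-trivial irreducible
    characters $\chi$, then
    $|XY|\ge\frac12\min\big(|G|,\,\lambda^{-2}|X|\big)$.
  \end{enumerate}
\end{lem}

\begin{proof}
  For (a) see \cite{NP}. Let $u$ be the uniform measure on $X$ and
  $\nu$ a probability measure on $Y$ which acts with norm at most
  $\lambda$ in each non-trivial irreducible representation. Then
  $1/|XY|\le\|u*\nu\|_2^2\le1/|G|+\lambda^2/|X|$. This gives (d).
  For the uniform measure on $Y$ Plancherel's formula allows
  $\lambda^2=|G|/(m(G)|Y|)$, which gives (b). The distribution of a
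  random commutator acts as the scalar $\chi(1)^{-2}$, which gives (c).
\end{proof}

\begin{fact} \label{lie}
  \begin{enumerate}[(a)]
  \item \textup{(Landazuri, Seitz \cite{LS})} A quasi-simple group $L$ of
    Lie type of rank $r$ over $\Fq$ has $m(L)\gg q^r$. (For Suzuki and
    Ree groups $q$ denotes the square root of the size of the field.)
  \item \textup{(Gluck \cite{Gl})} If $L$ is a simple classical group
    over $\Fq$ and $1\ne g\in L$, then $|\chi(g)|\ll q^{-1/2}\chi(1)$
    for all non-trivial irreducible characters $\chi$.
  \item \textup{(Weisfeiler \cite{We}, Collins \cite{Co})} A finite
    group $\Gamma\le GL(n,F)$ has a normal subgroup $H\ge O_p(\Gamma)$
    of index $n^{O(n)}$ such that $H/O_p(\Gamma)$ is a central product
    of an abelian group and quasi-simple groups of Lie type of
    characteristic $p$.
  \end{enumerate}
\end{fact}

\section{Closure in bounded degree}

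We embed $GL(n,F)$ in the affine space of dimension $N=2n^2$ by
$g\mapsto(g,g^{-1})$. Degrees of polynomials and of closed sets refer
to this embedding. Translations and inversion are then linear maps, so
they preserve degrees. The following closure operation was used by Nie
and Wang \cite{NW} in finite field geometry.

\begin{defn}
  Let $X\subseteq GL(n,F)$ and let $d\ge0$ be real. We write $\cl_d(X)$
  for the set of common zeros in $GL(n,F)$ of the polynomials of degree
  at most $d$ which vanish on $X$. We write $\rk_d(X)$ for the dimension
  of the space of functions on $X$ given by polynomials of degree at
  most $d$. We say that $X$ is \emph{$d$-dense} in an irreducible closed
  set $Z$ if $Z\subseteq\cl_d(X\cap Z)$.
\end{defn}

In this section $S\le GL(n,F)$ is a connected closed subgroup.

\begin{lem} \label{closure}
  \begin{enumerate}[(a)]
  \item The operation $\cl_d$ commutes with translations and inversion,
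    and $\cl_d(X)\cl_d(Y)\subseteq\cl_d(XY)$.
  \item If $X\subseteq S$ and a union of $l$ left translates of $X$ is
    $d$-dense in $S$, then $X$ is $(d/l)$-dense in $S$.
  \end{enumerate}
\end{lem}

\begin{proof}
  If $\phi$ has degree at most $d$ then $\phi(xy)$ has degree at most
  $d$ in each of $x$ and $y$, and (a) follows by treating one variable
  at a time. For (b), multiply together $l$ translates of a polynomial
  which vanishes on $X$ but not on $S$.
\end{proof}

We shall need (b) when $l$ is a very high power of $K$, and then the
loss is too large. The next lemma replaces $l$ by $l^{1/h}$ at the
price of $h$ dimensions.

\begin{lem}[Covering Lemma] \label{covering}
  Let $X\subseteq S$ and suppose that a union of at most $l$ left
  translates of $X$ is $e$-dense in $S$. Let $h$ be a positive integer
  and $d\le e/(10Nh\,l^{1/h})$. Then $S\cap\cl_d(X)$ has codimension
  less than $h$ in $S$.
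\end{lem}

\begin{proof}
  This is trivial for $d<1$. Otherwise, rounding down, we may assume
  that $d,e$ are positive integers with $e\ge5Nh\,l^{1/h}d$.
  Put $E=\lfloor e/(Nd)\rfloor\ge4h\,l^{1/h}$.

  We first bound the growth of $\rk_i(S)$. Fix a monomial order
  refining the degree. Then $\rk_i(S)$ counts the standard monomials of
  degree at most $i$ for the ideal of $S$. After homogenising these
  form a set $M_i$ of monomials of degree $i$ in $N+1$ variables, and
  every divisor of degree $i$ of a member of $M_{i+1}$ lies in $M_i$.
  Count the pairs $(\mu,x)$, where $\mu\in M_{i+1}$ and $x$ is a
  variable, with weight equal to the exponent of $x$ in $\mu$. This gives
  $(i+1)\rk_{i+1}(S)\le(i+1+N)\rk_i(S)$. Therefore
  \begin{equation} \label{eq:upper}
    \rk_{e+Ed}(S)\le(1+N/e)^{Ed}\rk_e(S)\le3\rk_e(S)\le3l\,\rk_e(X) \;.
  \end{equation}

  Suppose that the conclusion fails. As $F$ is infinite, we can choose
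  one after the other polynomials $\phi_1,\dots,\phi_h$ of degree at most
  $d$ vanishing on $X$, such that all components of their common zero
  set $W\subseteq S$ have codimension $h$. Let $U$ be a space of
  polynomials of degree at most $e$ which has dimension $\rk_e(X)$ and
  restricts injectively to $X$.

  We claim that there is no non-trivial relation $\sum_a u_a\phi^a=0$
  on $S$ with $u_a\in U$, where $\phi^a=\phi_1^{a_1}\cdots\phi_h^{a_h}$.
  Otherwise take $a$ of least total degree with $u_a\ne0$, and a
  component $W_0$ of $W$ on which $u_a$ is not identically zero.
  In the local ring of $S$ along $W_0$ the element $u_a$ is a unit and
  the $\phi_i$ form a system of parameters. This contradicts the analytic
  independence of systems of parameters \cite[Proposition~11.20]{AM}.

  Using all $a$ of total degree at most $E$ we obtain
  $$
  \rk_{e+Ed}(S)\ge\binom{E+h}{h}\rk_e(X)\ge(E/h)^h\rk_e(X)\ge4l\,\rk_e(X) \;,
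  $$
  contrary to \eqref{eq:upper}.
\end{proof}

\begin{lem} \label{hypersurface}
  Let $B,Y\subseteq S$ be finite non-empty sets and $1\le d\le Q$.
  If $B$ is $Q$-dense in $S$ and $Y$ is not $d$-dense in $S$, then
  $$
  |Y|\le\frac{2Nd\log(Q+1)}{Q}\,|BY^{-1}| \;.
  $$
\end{lem}

\begin{proof}
  There is a $Q$-dense subset $B_0\subseteq B$ of size
  $\rk_Q(B)\le(Q+1)^N$. For a uniformly random $g\in BY^{-1}$, each
  $b\in B$ lies in $gY$ with probability $\beta=|Y|/|BY^{-1}|$.
  By Lemma~\ref{closure}(b), no $l=\lfloor Q/d\rfloor$ translates of $Y$
  cover $B_0$. Choosing them independently we find that
  $1\le(Q+1)^N\exp(-\beta l)$.
\end{proof}

\section{Growth of closed sets in groups}

Call a closed subset $\Sigma$ of a connected algebraic group $G$
\emph{generating} if those of its irreducible components which contain
$1$ generate $G$. In this case
\begin{equation} \label{eq:trivial}
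  \dim\overline{Y\Sigma}>\dim Y
  \quad\text{for every irreducible closed } Y\subsetneq G \;.
\end{equation}
Indeed, otherwise $YX=Y$ for each component $X\ni1$, and so $YG=Y$.
Hence if $\Sigma$ has codimension $c$ then $\Sigma^{c+1}$ is dense.
This bound would cost a factor $\log r$ in the exponent of
Theorem~\ref{main}. In this section we improve it in the range
$r\ll c\ll r^2$.

\begin{thm} \label{closed-growth}
  Let $S$ be an adjoint simple algebraic group of rank $r$ over $F$ and
  $\Sigma$ a generating closed subset of codimension at most $c$.
  \begin{enumerate}[\indent(a)]
  \item $\Sigma^k$ is dense in $S$ for some $k=O(c^{4/3}r^{-2/3}+r)$.
  \item If $c<r/3$ then $\Sigma^3=S$.
  \end{enumerate}
\end{thm}

In the next two lemmas $V=F^n$, and $G$ is $GL(V)$, $Sp(V)$ or $SO(V)$,
with $n$ even in the last case if $p=2$. The group $G$ acts on
$\End(V)=V\otimes V^*$ by conjugation.

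\begin{lem} \label{small-orbit}
  Let $1/n\le\gamma\le1/100$. If the orbit of $\xi\in\End(V)$ has
  dimension at most $3\gamma n^2$, then $\xi-\lambda$ has rank at most
  $24\gamma n$ for some $\lambda\in F$.
\end{lem}

\begin{proof}
  Suppose that the tuple $(v_1,\xi v_1,\dots,v_s,\xi v_s)$ is linearly
  independent. By Witt's theorem its $G$-orbit has dimension at least
  $2sn-s(2s+1)$. Its orbit under the centraliser of $\xi$ has dimension
  at most $sn$. Hence $sn-s(2s+1)\le3\gamma n^2$, which is false for
  $s=\lfloor6\gamma n\rfloor+1$. So a maximal such tuple spans a space
  $W$ of dimension at most $12\gamma n$. By maximality $\xi v\in W+Fv$
  for all $v$ in a complement $V'$ of $W$. Therefore
  $(\xi-\lambda)V'\subseteq W$ for some $\lambda$, and $\xi-\lambda$ has
  rank at most $2\dim W$.
\end{proof}

\begin{lem}[Expansion Lemma] \label{expansion}
  Let $1/n\le\gamma\le10^{-15}$, and put
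  $$
  c=\gamma n^2\;,\quad t=\gamma^{1/3}n/400\;,\quad j=\lceil c/t\rceil\;.
  $$
  Let $\Sigma\subseteq G$ be a generating closed set of codimension at
  most $c$, and $Y\subseteq G$ an irreducible closed set of codimension
  $c_Y\ge\max(\gamma^{4/3}n^2,4n)$. Then
  $\dim\overline{Y\Sigma^{j+1}}\ge\dim Y+t$.
\end{lem}

\begin{proof}
  Suppose not. We shall find a proper invariant subspace in $V$ or $V^*$.
  Note that $c/t=400\gamma^{2/3}n\le2t<n$.

  \emph{Step 1: linearisation.}
  Let $X$ be a component of $\Sigma$ of codimension at most $c$. Take
  smooth points $y\in Y$, $x_0\in X$, and let
  $\mathfrak y,\mathfrak x\le\mathfrak g=\Lie(G)$ be the tangent spaces
  at $1$ of $y^{-1}Y$ and $Xx_0^{-1}$. For $x\in\Sigma^j$ consider the
  map $(u,v)\mapsto uxvx^{-1}$ on $y^{-1}Y\times Xx_0^{-1}$. The rank of
  its differential at the smooth point $(1,1)$ is at most the dimension
  of its image, so
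  $$
  \dim\big(\mathfrak y+\Ad(x)\mathfrak x\big)\le\dim\overline{YxX}
  <\dim\mathfrak y+t \;.
  $$
  There is a $G$-equivariant linear map $\mathfrak g^*\to\End(V)$ with
  kernel of dimension at most $n$. For $GL(V)$ it is given by the trace
  form. In the other cases take the transpose of the map
  $\End(V)\to\mathfrak g$, $a\mapsto a-a^*$, where $a^*$ is the adjoint
  of $a$; the cokernel of this map has dimension at most $n$.
  Let $\CN,\CN'\le\End(V)$ be the images of the annihilators of
  $\mathfrak y$ and $\mathfrak x$. Then $\dim\CN\ge c_Y-n$,
  $\dim\CN'\le c$, and
  \begin{equation} \label{eq:almost}
    \dim(\CN\cap x\CN')>\dim\CN-t\quad\text{for all }x\in\Sigma^j\;.
  \end{equation}
  In particular this holds for all $x\in X$.

  \emph{Step 2: elements of small rank.}
  By \eqref{eq:almost} the closed set
  $\{(x,\xi)\in X\times\CN\mid\xi\in x\CN'\}$ has a component of
  dimension greater than $\dim X+\dim\CN-t$. Its projection $Z$ to $\CN$
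  has dimension greater than $\dim\CN-t$, and the fibre over each
  $\xi\in Z$ has dimension greater than $\dim X-t$. On the other hand
  this fibre has dimension at most $\dim\CN'+\dim C_G(\xi)$. So the
  orbit of $\xi$ has dimension at most $2c+t\le3c$.

  By Lemma~\ref{small-orbit} the set of elements of rank at most
  $24\gamma n$ in $\CN+F\cdot1$ has a component $Z_1$ of dimension greater
  than $\dim\CN-t-1$. Let $\eta\in Z_1$ have maximal rank. The tangent
  space of $Z_1$ at $\eta$ lies in that of the corresponding
  determinantal variety, which is
  $\{\zeta\mid\zeta(\ker\eta)\subseteq\im\eta\}$.

  By a \emph{pair} we mean a subspace $P=U\oplus U'$ of $V\oplus V^*$
  with $U\le V$ and $U'\le V^*$. We set $[P]=U\otimes V^*+V\otimes U'$.
  The pair $P=\im\eta\oplus(\ker\eta)^\perp$ has dimension at most
  $48\gamma n$, and by the above
  \begin{equation} \label{eq:pair}
    \dim(\CN\cap[P])>\dim\CN-t-2\ge c_Y/2>4t\dim P \;.
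  \end{equation}

  \emph{Step 3: an extremal pair.}
  Choose a pair $P_0$ which maximises $\dim(\CN\cap[P_0])-4t\dim P_0$.
  By \eqref{eq:pair} we have $P_0\ne0$. Let $P_1$ be any pair with
  $\dim P_1\le2t$, and put $e=\dim P_0/(P_0\cap P_1)$. By maximality
  $$
  \dim(\CN\cap[P_0])-\dim(\CN\cap[P_0\cap P_1])\ge4te \;.
  $$
  Writing $P_i=U_i\oplus U_i'$ and using bases adapted to these
  subspaces, we see that
  $[P_0]\cap[P_1]=[P_0\cap P_1]+U_0\otimes U_1'+U_1\otimes U_0'$.
  Thus $[P_0\cap P_1]$ has codimension at most $e\dim P_1\le2te$ in
  $[P_0]\cap[P_1]$. It follows that
  \begin{equation} \label{eq:image}
    \dim\big((\CN\cap[P_0])+[P_1]\big)/[P_1]\ge2te \;.
  \end{equation}

  \emph{Step 4: adding translates.}
  Call a pair $P_1$ \emph{heavy} if $\dim(\CN'\cap[P_1])\ge t\dim P_1$.
  A heavy pair has dimension at most $c/t\le2t$. We claim that if $P_1$
  is heavy and $x\in\Sigma^j$, then $P_2=P_1+x^{-1}P_0$ is heavy.
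  We may assume that $e=\dim P_2/P_1\ge1$. By \eqref{eq:image} applied to
  $xP_1$, the image of $x^{-1}(\CN\cap[P_0])$ modulo $[P_1]$ has
  dimension at least $2te$. By \eqref{eq:almost} the image of
  $\CN'\cap[x^{-1}P_0]$ has dimension at least $2te-t\ge te$.
  This proves the claim.

  The zero pair is heavy, hence so are the pairs
  $P^{(i)}=\sum_{x\in\Sigma^i}x^{-1}P_0$ for $0\le i\le j$.
  They form an increasing chain of $j+1$ non-zero spaces of dimension at
  most $c/t\le j$. So $P^{(i)}=P^{(i+1)}$ for some $i<j$, and this pair
  is invariant under $\Span\Sigma=G$. Its dimension is less than $n$,
  which is impossible since $V$ and $V^*$ are irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed-growth}]
  (a) By \eqref{eq:trivial} we may assume that $r$ is large. Then $S$ is
  the image of one of the above groups $G$, with $r<n\le2r+1$, under an
  isogeny or under $GL(V)\to PGL(V)$. (For type $B_r$ in characteristic
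  $2$ take $G=Sp(V)$.) The preimage of $\Sigma$ is generating and has the
  same codimension, so we work in $G$.

  Put $\gamma=c/n^2$. If $\gamma<1/n$ or $\gamma>10^{-15}$ then
  \eqref{eq:trivial} suffices. Otherwise we start with a largest
  component of $\Sigma$ and apply Lemma~\ref{expansion} repeatedly, each
  time passing to a largest component. After at most $j$ applications
  the codimension is less than $\max(\gamma^{4/3}n^2,4n)$, and we finish
  with \eqref{eq:trivial}. The number of factors used is
  $O(j^2+\gamma^{4/3}n^2+n)=O(c^{4/3}n^{-2/3}+n)$.

  (b) Let $G$ be the simply connected cover of $S$, split over
  $\mathbb F_p$, and $X$ a largest component of the preimage of $\Sigma$.
  It is defined over some finite field. For all large extensions $\Fq$ of
  this field the Lang--Weil estimate gives
  $|X(\Fq)|\ge\frac12q^{-c}|G(\Fq)|$. Hence $X(\Fq)^3=G(\Fq)$ for large
  $q$, by Fact~\ref{lie}(a) and Lemma~\ref{gowers}(a).
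\end{proof}

\section{Spreading density in a simple group}

In this section and the next one we use the following setting.
Let $n\ge2$ and $K\ge n^n$. Let $S$ be an adjoint simple algebraic group
of rank $s\le n$ and dimension $D\le n^2$, embedded in $GL(D,F)$ so that
the non-zero weights are the roots, each with multiplicity one.
Let $B\subset S$ be a $K$-approximate group. Note that $D\le4s^2$, and
that the Weyl group of $S$ has order at most $(2s)^s\le K^2$.

We show that if $B$ is dense in enough small subvarieties, then it is
almost as dense in the whole group. The Spreading Theorem of \cite{PS}
has a similar role, but it passes to a high power of $B$, which we
cannot afford.

\begin{thm} \label{spreading}
  If $S\cap\cl_Q(B)$ is a generating closed subset of $S$, then $B$ is
  $QK^{-O(1)}$-dense in $S$.
\end{thm}

\begin{proof}
  Put $c_i=D/2^i$. We define $Q=d_0\ge d_1\ge\dots$ so that
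  $\Sigma_i=S\cap\cl_{d_i}(B)$ has codimension at most $c_i$. Each
  $\Sigma_i$ contains $\Sigma_0$, so it is generating.

  Suppose that $d_i$ is defined and $c_i\ge s/3$. By
  Theorem~\ref{closed-growth}(a) and Lemma~\ref{closure}(a), the set
  $B^{k_i}$ is $d_i$-dense in $S$ for some $k_i=O(c_i^{4/3}s^{-2/3}+s)$.
  It is covered by $K^{k_i}$ translates of $B$. By
  Lemma~\ref{covering} with $h=\lceil c_i/2\rceil$ and $N=2D^2$ we may take
  $$
  d_{i+1}=d_i\big/\big(20D^3K^{2k_i/c_i}\big) \;.
  $$
  We stop at the first index $I$ with $c_I<s/3$. Then $I=O(\log n)$, so
  $(20D^3)^I\le K^{O(1)}$. Since $s/3\le c_i\le4s^2$ for $i<I$,
  summing two geometric series gives
  $$
  \sum_{i<I}\frac{k_i}{c_i}\ll
  \sum_{i<I}\Big(\frac{c_i}{s^2}\Big)^{1/3}+\sum_{i<I}\frac{s}{c_i}\ll1 \;.
  $$
  Hence $d_I\ge QK^{-O(1)}$. By Theorem~\ref{closed-growth}(b) the set
  $B^3$ is $d_I$-dense in $S$, so $B$ is $(d_I/K^2)$-dense by
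  Lemma~\ref{closure}(b).
\end{proof}

\section{A dichotomy for maximal tori}

In this section we assume in addition that $B$ is $Q$-dense in $S$,
where $Q\ge K^C$. We count regular elements in maximal tori as in
\cite{PS} and \cite{BGT}. The usual upper bound for the number of points
on a subtorus is replaced by an estimate on a single hypersurface.

The characteristic polynomial of $x\in S$ has the form
$(z-1)^s\delta_z(x)$. For each $z\in F$ the class function $\delta_z$ is
a polynomial of degree at most $D$. On a maximal torus it equals
$\prod_\alpha(z-\alpha(x))$, where $\alpha$ runs over the roots, so it
does not vanish on $S$. Call $x$ \emph{regular} if $\delta_1(x)\ne0$.
A regular element is semisimple and lies in a unique maximal torus.
Lemma~\ref{hypersurface} gives
\begin{equation} \label{eq:hyper}
  \big|\{x\in B^{10}\mid\delta_z(x)=0\}\big|\le Q^{-1/2}|B|
  \quad\text{for all }z\in F\;.
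\end{equation}

\begin{lem} \label{sweep}
  Let $T$ be a maximal torus and $Y\subseteq B^8\cap T$ a set of regular
  elements on which some root is constant. Then
  $|Y|\le K^{O(1)}Q^{-1/2}|B^2\cap T|$.
\end{lem}

\begin{proof}
  Let $z$ be the constant value. The map $(y,b)\mapsto y^b$ sends
  $Y\times B$ into the set in \eqref{eq:hyper}. If $y^b=y_1^{b_1}$ then
  $b_1b^{-1}$ normalises $T$. So each fibre has size at most
  $$
  |B^2\cap N_S(T)|\le|N_S(T):T|\cdot|B^4\cap T|\le K^5|B^2\cap T| \;.
  $$
  Hence $|Y||B|\le K^5|B^2\cap T|\cdot Q^{-1/2}|B|$.
\end{proof}

\begin{lem}[Dichotomy Lemma] \label{dichotomy}
  A maximal torus $T$ contains either no regular element of $B^4$, or at
  least $Q^{1/3}$ regular elements of $B^2$.
\end{lem}

\begin{proof}
  Let $x\in B^4\cap T$ be regular and put $U=B^2\cap T$.
  Lemma~\ref{sweep} with $Y=\{x\}$ gives $|U|\ge2Q^{1/3}$. It remains to
  show that at least half of the elements of $U$ are regular.

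  If not, then some root $\alpha_1$ equals $1$ on a set $U_1\subseteq U$
  with $|U_1|\ge|U|/2D$. As long as there is a root $\alpha_{i+1}$ which
  is not constant on $U_i$ but is constant on a subset of size at least
  $|U_i|/2D$, we let $U_{i+1}$ be such a subset. The lattices spanned by
  $\alpha_1,\dots,\alpha_i$ increase strictly. Normalise the root lattice
  to be integral, with roots of squared length at most $6$. A step which
  raises the rank multiplies the Gram determinant by at most $6$, and any
  other step divides it by at least $4$. So the process stops with a set
  $U_k$, $k\le3s$, and $|U_k|\ge(2D)^{-3s}|U|\ge K^{-O(1)}|U|$.

  Take $u\in U_k$ and consider $xu^{-1}U_k\subseteq B^8\cap T$. A root
  $\alpha$ which is constant on this set has the value $\alpha(x)\ne1$.
  Any other root equals $1$ on a proportion less than $1/2D$ of it. So at
  least half of its elements are regular. As $\alpha_1$ is constant on
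  them, this contradicts Lemma~\ref{sweep}.
\end{proof}

\begin{cor} \label{pivot}
  Let $\Delta$ be the finite group generated by $B$. For some maximal
  torus $T$ we have $|B|\ge Q^{1/3}K^{-3}\,|\Delta:\Delta\cap T|$.
\end{cor}

\begin{proof}
  By density $B$ contains a regular element; let $T$ be its maximal
  torus. If a maximal torus contains a regular element of $B^2$, then its
  conjugate by any $b\in B$ contains one of $B^4$, hence $Q^{1/3}$ of
  $B^2$. So this holds for all $\Delta$-conjugates of $T$. There are at
  least $|\Delta:\Delta\cap T|/K^2$ of them and they have no regular
  elements in common. Finally $|B^2|\le K|B|$.
\end{proof}

\section{Finding and using quasirandom subgroups}

The results above apply to simple sections of a linear group. Here we
pass from sections to subgroups. Statements of this kind are proved in
\cite{PS} and \cite{EMPS}; we need a version in which all constants are
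absolute.

\begin{lem} \label{perfect}
  Let $P\ne1$ be a finite perfect group such that $P/\Sol(P)$ is a direct
  product of simple groups $\Gamma_i$ with $m(\Gamma_i)\ge m_0$.
  Then $m(P)\ge\sqrt{m_0}$.
\end{lem}

\begin{proof}
  Let $\rho$ be a non-trivial irreducible representation of degree $k$.
  The image $\bar P$ of $P$ in $PGL(k,\mathbb C)$ is non-trivial, and acts
  faithfully on $k\times k$ matrices by conjugation. If $\Sol(\bar P)=1$
  then $\bar P$ contains some $\Gamma_i$, so $k^2\ge m_0$.

  Otherwise $\bar P$ has an abelian normal subgroup $M\ne1$. The
  characters of $M$ occurring in the space of matrices generate the dual
  of $M$, and $P$ permutes them. Suppose that it fixes them all. Then $M$
  is central in $\bar P$. For $x\in P$ with image in $M$, the map
  $g\mapsto\rho([x,g])$ is a homomorphism to the scalars, so it is
  trivial. By Schur's lemma $M=1$, a contradiction.

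  So $P$ induces a non-trivial permutation group of degree at most
  $k^2$, and this group maps onto some $\Gamma_i$. Take a minimal subgroup
  mapping onto $\Gamma_i$, and in it the stabiliser of a point which it
  moves. The image of this stabiliser is a proper subgroup of $\Gamma_i$
  of index at most $k^2$. Again $k^2\ge m_0$.
\end{proof}

The next proof is the affine conjugating trick of \cite{EMPS}, arranged
so that the normal subgroup need not be abelian.

\begin{lem} \label{trick}
  Let $B$ be a $K$-approximate group generating a finite group $E$ with
  $m(E)\ge K^C$, and let $M$ be a minimal normal subgroup of $E$. If $B$
  maps onto $E/M$ and onto $E/C_E(M)$, then $|B|\ge K^{-O(1)}|E|$.
\end{lem}

\begin{proof}
  If $B^3\cap M=1$ then $B$ is closed under multiplication, because it
  maps onto $E/M$, and so $B=E$. Otherwise let $Y$ be the union of the
  conjugates of $B^3\cap M$. It is a symmetric normal subset which
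  contains $1$ and generates $M$. Since $B$ maps onto $E/C_E(M)$ we have
  $Y\subseteq B^5$. Put
  $$
  W=\big\{x\in M\;\big|\;[x,g]\in Y^3\text{ for all }g\in E\big\} \;.
  $$

  Suppose that $x\in M$ and $[x,g]\in Y^6$ for all $g$. We claim that
  $x\in W$. As $Y^6$ is covered by $K^{29}$ left translates of $B$, there
  is a set $X\subseteq E$ with $|X|\ge|E|/K^{29}$ such that the elements
  $[x,g]$, $g\in X$, lie in one translate. For $g,h\in X$ we get
  $(x^g)^{-1}x^h\in B^2\cap M\subseteq Y$, and conjugating by $g^{-1}$
  gives $[x,hg^{-1}]\in Y$. By Lemma~\ref{gowers}(a) we have
  $(Xg^{-1})^3=E$. The claim follows from the identity
  $[x,uv]=[x,v][x,u]^v$.

  By the claim and the identity $[xy,g]=[x,g]^y[y,g]$, the set $W$ is
  closed under multiplication. It contains $Y$, so $W=M$. Hence for
  $u,g\in E$ and $x\in M$ we have $[ux,g]=[u,g]^x[x,g]\in[u,g]Y^6$.
  Since $E=BM$, applying this in both variables shows that each
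  commutator of $E$ lies in $Y^6B^4Y^6\subseteq B^{64}$. As
  $|B^{65}|\le K^{64}|B|$, Lemma~\ref{gowers}(c) gives $|B^{65}|\ge|E|/2$.
\end{proof}

\begin{prop} \label{lifting}
  Let $A$ be a $K$-approximate group and $H$ a finite subgroup of the
  ambient group. Let $\pi_i:H\to\Gamma_i$ be a non-empty family of
  homomorphisms to non-abelian simple groups, with $\bigcap_i\ker\pi_i$
  soluble. Suppose that $\pi_i(A^6\cap H)=\Gamma_i$ and
  $m(\Gamma_i)\ge m_0\ge K^C$ for all $i$. Then $A^{18}$ contains a
  subgroup $P\ne1$ with $m(P)\ge\sqrt{m_0}$.
\end{prop}

\begin{proof}
  Let $P\le H$ be minimal such that $\pi_i(A^6\cap P)=\Gamma_i$ for all
  $i$. Then $B=A^6\cap P$ generates $P$. Let $P'$ be the derived subgroup.
  The $K^{O(1)}$-approximate group $\pi_i(A^{24}\cap P')$ contains all
  commutators of $\Gamma_i$. By Lemma~\ref{gowers}(c) it has at least
  $K^{-O(1)}|\Gamma_i|$ elements, and hence so has $\pi_i(A^2\cap P')$.
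  By Lemma~\ref{gowers}(a) we get $\pi_i(A^6\cap P')=\Gamma_i$.
  Thus $P$ is perfect.

  The image of $P$ in $\prod_i\Gamma_i$ is a subdirect product, so it
  projects isomorphically onto the product of some of the $\Gamma_i$.
  This image is $P/\Sol(P)$. Therefore $B$ maps onto every simple quotient
  of $P$, and $m(P)\ge\sqrt{m_0}$ by Lemma~\ref{perfect}.

  Take a chief series $P=P_0>P_1>\dots$ passing through $\Sol(P)$. We show
  by induction that $B^3$ maps onto each $P/P_k$. Suppose that this holds
  for $k$, and put $E=P/P_{k+1}$, $M=P_k/P_{k+1}$. If $M$ is abelian then
  $E/C_E(M)$ is a quotient of $E/M$, and otherwise it is a simple quotient
  of $P$. So Lemma~\ref{trick} applies to the image of $B^3$ in $E$.
  It follows that the image of $B$ has at least $K^{-O(1)}|E|$ elements,
  and by Lemma~\ref{gowers}(a) its cube is $E$. Note that no loss
  accumulates in this induction. We conclude that $P=B^3\subseteq A^{18}$.
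\end{proof}

A single quasirandom subgroup, however small, is enough for our purpose.

\begin{prop} \label{using}
  Let $A$ be a $K$-approximate group generating a quasi-simple classical
  group $\tilde L$ over $\Fq$, with simple quotient $L$, where $q\ge K^C$.
  If $A^{18}$ contains a subgroup $P\ne1$ with $m(P)\ge K^C$, then
  $|A|\ge|L|/2K^6$.
\end{prop}

\begin{proof}
  If a conjugate $P_1$ of $P$ lies in $A^{18}$, then
  $|A^2\cap P_1|\ge|P_1|/K^{17}$, and $P_1\subseteq A^6$ by
  Lemma~\ref{gowers}(a). Then $P_1^a\subseteq A^8$ for all $a\in A$.
  By induction $A^6$ contains every conjugate of $P$. As $P$ is perfect it
  is not central. So the image of $A^6$ in $L$ contains a non-trivial
  conjugacy class. By Fact~\ref{lie}(b) and Lemma~\ref{gowers}(d) the
  image of $A^7$ has at least $|L|/2$ elements.
\end{proof}

\section{Linear groups}

We now attach a connected algebraic group to an approximate group of
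matrices, and treat the two cases described in the introduction.

\begin{defn}
  For a finite set $A\subset GL(n,F)$ let $R_Q(A)$ be the subgroup
  generated by the sets $Z^{-1}Z$, where $Z$ runs over the irreducible
  closed subsets of $GL(n,F)$ in which $A$ is $Q$-dense.
\end{defn}

This subgroup is closed and connected, see \cite[Section~7.5]{Hu}.

\begin{thm} \label{insoluble}
  Let $A\subset GL(n,F)$ be a $K$-approximate group, $K\ge n^n$ and
  $Q\ge K^C$. If $R_Q(A)$ is not soluble, then $A^{18}$ contains a
  subgroup $P\ne1$ with $m(P)\ge Q^{1/8}$.
\end{thm}

\begin{proof}
  Put $R=R_Q(A)$ and $\Gamma=\Span{A^2\cap R}$. This group is finite; let
  $H\le\Gamma$ be given by Fact~\ref{lie}(c). Let $R_i$ be the closed
  connected normal subgroups of $R$ for which $R/R_i$ is a simple
  algebraic group, possibly with finite centre. The action on
  $\Lie(R/R_i)$ gives a homomorphism $\pi_i$ of $R$ onto an adjoint simple
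  group $S_i$, and $\bigcap_i\ker\pi_i$ is soluble. We check that
  Proposition~\ref{lifting} applies to the groups $\pi_i(H)$ with
  $m_0=Q^{1/4}$. Fix $i$ and write $\pi=\pi_i$, $S=S_i$,
  $\Gamma_0=\pi(H)$ and $B=\pi(A^2\cap R)$.

  The module $\Lie(R)/\Lie(R_i)$ is a subquotient of the space of
  $n\times n$ matrices under conjugation. So $\pi$ is given by polynomials
  of degree at most $2$. If $A$ is $Q$-dense in $Z$ then
  $Z^{-1}Z\subseteq\cl_Q(A^2\cap R)$ by Lemma~\ref{closure}(a), hence
  $\pi(Z^{-1}Z)\subseteq\cl_{Q/2}(B)$. These images are irreducible,
  contain $1$ and generate $S$. By Theorem~\ref{spreading} the
  $K^3$-approximate group $B$ is $QK^{-O(1)}$-dense in $S$.

  Next we identify $\Gamma_0$. As $|\Gamma:H|\le K^{O(1)}$, it is
  $2$-dense in $S$ by Lemma~\ref{closure}(b). Suppose that $x\ne1$ and $y$
  belong to commuting normal subgroups of $\Gamma_0$. The quadratic
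  equations $x^gy=yx^g$ hold for $g\in\Gamma_0$, hence for all $g\in S$.
  Since $S$ is simple as an abstract group, $y=1$. Thus
  $\Sol(\Gamma_0)=1$ and $\Gamma_0$ is not a proper direct product.
  By the structure of $H$, it is a simple group of Lie type of
  characteristic $p$. Its rank $s_0$ is at most $n$, since it has a
  non-trivial projective representation on a subquotient of $F^n$
  (see \cite[Proposition~5.4.13]{KL}).

  Let $q_0$ be the field parameter of $\Gamma_0$. An abelian
  $p'$-subgroup of $\Gamma_0$ normalises a Frobenius-stable maximal torus
  of the corresponding algebraic group \cite[II.5.16]{SS}. So its order is
  at most $(2s_0)^{s_0}(q_0+1)^{s_0}$, which is at most
  $K^{O(1)}m(\Gamma_0)$ by Fact~\ref{lie}(a).

  Put $B_0=\pi(A^2\cap H)$. The set $A^2\cap R$ is covered by $K^{O(1)}$
  translates of $A^2\cap H$. With $T$ as in Corollary~\ref{pivot} we obtain
  $$
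  |B_0|\ge K^{-O(1)}|B|\ge Q^{1/3}K^{-O(1)}|\Gamma_0:\Gamma_0\cap T|
  \ge Q^{1/4}\,\frac{|\Gamma_0|}{m(\Gamma_0)} \;.
  $$
  In particular $m(\Gamma_0)\ge Q^{1/4}$. Since $|B_0^2|\le K^3|B_0|$,
  Lemma~\ref{gowers}(b) forces $|B_0^2|\ge|\Gamma_0|/2$. Then
  $B_0^3=\Gamma_0$ by Lemma~\ref{gowers}(a), as required.
\end{proof}

For the soluble case we need a short list of lines which determines a
matrix.

\begin{lem} \label{frame}
  Let $1\in A\subset GL(n,F)$ be a finite set generating an irreducible
  group which has no proper subgroup of index at most $n$. For every line
  $\ell\le F^n$ there are $g_1,\dots,g_{2n}\in A^{2n}$ such that only
  scalar matrices preserve all the lines $g_i\ell$.
\end{lem}

\begin{proof}
  The span of the set of lines $A^j\ell$ increases with $j$ until it is
  invariant, so $A^{n-1}\ell$ contains $n$ independent lines. For
  $j\ge n-1$ let $\mathcal D_j$ be the algebra of matrices which preserve
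  each line in $A^j\ell$. These are diagonalisable algebras of dimension
  at most $n$, and $\mathcal D_{j+1}=\bigcap_{a\in A}a\mathcal D_ja^{-1}$.
  If $\mathcal D_{j+1}=\mathcal D_j$ then $\Span A$ permutes the common
  eigenspaces of $\mathcal D_j$. By our assumptions there is only one
  eigenspace. Hence $\mathcal D_{2n-2}$ consists of scalars. Start with
  $n$ independent lines, and add lines from $A^{2n-2}\ell$ one by one so
  that the algebra preserving them decreases each time.
\end{proof}

\begin{thm} \label{soluble}
  Let $A\subset SL(n,F)$ be a $K$-approximate group which satisfies the
  assumptions of Lemma~\ref{frame}, and let $Q$ be a positive integer.
  If $R_Q(A)$ is soluble then $|A|\le(QK)^{O(n^2)}$.
\end{thm}

\begin{proof}
  Give each irreducible closed set $W\subseteq GL(n,F)$ the weight
  $w(W)=\deg(W)(2Q)^{\dim W}$. The weights are positive integers, so the
  maxima below exist. Choose $Z$ to maximise $|A\cap Z|/w(Z)^2$ and put
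  $X=A\cap Z$. Comparing $Z$ with $GL(n,F)$, which has degree at most
  $2^{n^2}$, we get
  \begin{equation} \label{eq:core}
    |A|\le(4Q)^{2n^2}|X| \;.
  \end{equation}
  By the Lie--Kolchin theorem $R_Q(A)$ fixes a line $\ell$.
  Let $g\in A^{2n}$. We claim that every $X'\subseteq X$ of size
  $\beta|X|>0$ contains at least $\beta^2K^{-4n}|X|$ elements which send
  $g\ell$ to the same line.

  Since $X'g\subseteq A^{2n+1}$, there are $Y\subseteq X'$ and
  $a\in GL(n,F)$ with $Yg\subseteq aA$ and $|Y|\ge\eta|X|$, where
  $\eta=\beta K^{-2n}$. Choose an irreducible closed $W\subseteq Z$ to
  maximise $|Y\cap W|/w(W)$. Then $Y$ is $Q$-dense in $W$. Otherwise, by
  B\'ezout's theorem, $Y\cap W$ is covered by irreducible closed subsets
  of $W$ of total weight at most $w(W)/2$, and one of them gives a larger
  ratio. So $A$ is $Q$-dense in $a^{-1}Wg$. Therefore $g^{-1}W^{-1}Wg$
  fixes $\ell$, that is, all elements of $W$ send $g\ell$ to the same line.
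  Put $\theta=w(W)/w(Z)$. The choices of $W$ and $Z$ give
  $$
  \theta\eta|X|\le\theta|Y|\le|Y\cap W|\le|A\cap W|\le\theta^2|X| \;.
  $$
  Hence $\theta\ge\eta$ and $|Y\cap W|\ge\eta^2|X|$, proving the claim.

  Put $l=16n^2K^{4n}$. Call $x\in X$ \emph{rare for $g$} if fewer than
  $|X|/l$ elements of $X$ send $g\ell$ to $xg\ell$. By the claim the rare
  elements form a proportion less than $1/4n$ of $X$. The other elements
  send $g\ell$ to at most $l$ lines. Now take $g_1,\dots,g_{2n}$ from
  Lemma~\ref{frame}. At least half of the elements of $X$ are not rare for
  any $g_i$, and the lines $xg_i\ell$ determine $x$ up to one of at most
  $n$ scalars. So $|X|\le2n\,l^{2n}$, and \eqref{eq:core} completes the
  proof.
\end{proof}

\section{Finite groups of Lie type}

It remains to put the two cases together.

\begin{proof}[Proof of Theorem~\ref{main}]
  For bounded $r$ the statement follows from Theorem~\ref{product}, in the
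  form without an implied constant \cite{PS}. So we assume that $r$ is
  large. Then $L$ is the simple quotient of a quasi-simple classical group
  $\tilde L\le SL(n,F)$ over $\Fq$ which is irreducible on $F^n$, where
  $r<n\le2r+1$. The centre of $\tilde L$ has order at most $n$, and
  $|\tilde L|\le q^{n^2}$.

  Put $K_0=r^r|A^3|/|A|$. We have to show that $A^3=L$ or
  $|A|\le K_0^{O(r^2)}$. Apply Fact~\ref{approx}(a) to the full preimage
  of $A$ in $\tilde L$. We obtain a $K$-approximate group $\tilde A$
  generating $\tilde L$, where $K$ is an integer with
  $n^n\le K\le K_0^{O(1)}$, such that $|A|\le|\tilde A|\le K|A|$.

  Let $Q=K^C$, where $C$ is a large absolute integer. If $q<Q$ then
  $|A|\le Q^{n^2}$ and we are done, so assume that $q\ge Q$. By
  Fact~\ref{lie}(a) we have $m(\tilde L)>n$, so $\tilde L$ has no proper
  subgroup of index at most $n$. If $R_Q(\tilde A)$ is soluble then
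  Theorem~\ref{soluble} gives $|A|\le K^{O(n^2)}$. Otherwise
  Theorem~\ref{insoluble} and Proposition~\ref{using} give
  $|A|\ge|L|/2K^7$. Since $m(L)\gg Q$, Lemma~\ref{gowers}(a) shows that
  $A^3=L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary}]
  By a theorem of Freiman \cite{Fr}, if $|A^2|<\frac32|A|$ then $A$ lies
  in a coset $xH=Hx$ of a subgroup $H$ of order $|A^2|$. Such an $H$ is
  normal in $L$, so $A^2=L$. Hence $A^3\ne L$ implies that
  $K=|A^3|/|A|\ge\frac32$. In this case Theorem~\ref{main} gives
  $|A|\le(r^rK)^{r^2/c}\le K^{O(r^3\log2r)}$, which is (a).

  For (b) we may assume that $1\in A$, and we consider
  $A,A^3,A^9,\dots$. Until $L$ is reached each step multiplies the size by
  at least $\frac32$, so after $O(r^3\log r)$ steps the size is at least
  $r^{2r^3/c}$. By Theorem~\ref{main} each later step raises the size at
  least to the power $1+c/2r^2$. So we reach $L$ in $O(r^2\log\log|L|)$
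  further steps. The last inequality holds since $\log|L|\ge r$.
\end{proof}

\section{Examples}

The examples of Pyber and Szab\'o \cite{PS} consist of a group of
diagonal matrices together with a few further generators, one of which
permutes the coordinates cyclically. We modify their construction in two
ways. The cycle is replaced by all adjacent transpositions, and the
orders of the diagonal entries increase geometrically along the diagonal.
Each generator then disturbs the diagonal group only slightly.

\begin{proof}[Proof of Theorem~\ref{example}]
  Put $n=r+1$. Let $l\ge(n+1)^3$ be an integer prime to $p$, and let $q$
  be a power of $p$ such that $l^{n-2}$ divides $q-1$. Let $H\le SL(n,q)$
  be the group of diagonal matrices of determinant $1$ whose entries
  satisfy
  $$
  t_1=t_2=1\;,\qquad t_i^{\,l^{i-2}}=1\quad\text{for }3\le i\le n\;.
  $$
  The entries $t_3,\dots,t_{n-1}$ can be chosen freely and they determine
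  $t_n$. Hence $|H|=l^{(r-1)(r-2)/2}$.

  Let $a,b$ generate the group $SL(2,q)$ which acts on the first two
  coordinates. They centralise $H$. For $2\le i\le n-1$ let $w_i$ send
  $e_i$ to $e_{i+1}$ and $e_{i+1}$ to $-e_i$, and fix the other basis
  vectors. The set $X=\{a,b,w_2,\dots,w_{n-1}\}$ generates $SL(n,q)$, since
  $\Span X$ contains the elementary matrices in all positions $(1,j)$ and
  $(j,1)$.

  The elements of $H$ with $t_{i+1}^{\,l^{i-2}}=1$ form a subgroup of index
  at most $l$ which is normalised by $w_i$. So $|HxH|\le l|H|$ for all
  $x\in X$. Products of three elements of $H\cup X$ which are not of this
  shape contribute at most $(n+1)^3|H|$ elements. Thus
  $$
  \big|(H\cup X)^3\big|\le nl|H|+(n+1)^3|H|\le(r+2)\,l\,|H| \;.
  $$
  Let $A$ be the image of $H\cup X$ in $L=PSL(n,q)$. As $H$ contains no
  non-trivial scalar, $|A|\ge|H|$, and the stated inequality follows.
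  Moreover $|A^3|\le l^2q^{n-3}<|L|$. Finally we let $l\to\infty$.
\end{proof}

\end{document}
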